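\documentclass{amsart}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}
\setlist[itemize]{label=--}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hyp}[theorem]{Hypothesis}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\A}{\mathbb{A}}\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\LL}{\mathbb{L}}
\newcommand{\Or}{\mathcal{O}}\newcommand{\h}{\mathrm{H}}\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\m}{\mathfrak{m}}\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}\newcommand{\V}{\mathtt{V}}\newcommand{\cX}{\mathcal{X}}
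\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\var}{var}

\begin{document}

\title{Bloch--Kato in rank zero for Rankin--Selberg motives of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider RACSDC automorphic representations of $\GL_n$ and $\GL_m$, with $n$ even and $m$ odd, over a CM field whose real subfield is abelian and is not $\Q$. We prove that if their central Rankin--Selberg $L$-value is non-zero, then the Bloch--Kato Selmer group vanishes at split ordinary primes with large Galois image. No relation between $n$ and $m$ is required, and the interlacing of weights is replaced by a mild parity condition. We assume the expected description of the cohomology of unitary Shimura varieties.
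\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a CM extension $E/F$, an even integer $n\geq2$ and an odd integer $m\geq1$. Let $\Pi_n$ and $\Pi_m$ be RACSDC (regular algebraic, conjugate self-dual, cuspidal) representations of $\GL_n(\A_E)$ and $\GL_m(\A_E)$. Let $V_n$ and $V_m$ be their $p$-adic Galois representations, Tate twisted to be pure of weights $-1$ and $0$. Put $V=\Hom(V_m,V_n)$, so that $L(V,s)=L(s+\frac12,\Pi_n\times\Pi_m^\vee)$. In analytic rank zero, the Bloch--Kato conjecture predicts
\begin{equation}\label{eq:BK}
L\big(\tfrac12,\Pi_n\times\Pi_m^\vee\big)\neq0\implies\h^1_f(E,V)=0.\tag{$\dagger$}
\end{equation}

In large degree, the main tool for bounding this Selmer group is the Gan--Gross--Prasad diagonal cycle. It underlies both the Euler system of Lai--Skinner \cite{LS} and the level raising method of Liu--Tian--Xiao--Zhang--Zhu \cite{LTXZZ}. It comes with two restrictions:
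\begin{itemize}
\item the degrees satisfy $|n-m|=1$;
\item the weights of $\Pi_n$ and $\Pi_m$ interlace at every archimedean place.
\end{itemize}
Neither restriction appears in the conjecture. This paper proves \eqref{eq:BK} without them.

\subsection{Main results}
At each $\tau$ in a CM type of $E$, the representation $\Pi_n$ has half-integral weights $a_{\tau,1}>\dots>a_{\tau,n}$, and $\Pi_m$ has integral weights (\S\ref{ss:Gal}). Call the intervals $(a_{\tau,2i},a_{\tau,2i-1})$ the \emph{odd gaps}. Our only condition on the weights is
\begin{equation}\label{eq:par}
\parbox{0.82\textwidth}{either the number of odd gaps containing no weight of $\Pi_m$, summed over all $\tau$, is even; or some odd gap contains at least two integers, not all of which are weights of $\Pi_m$.}\tag{par}
\end{equation}
It holds for interlacing weights, and whenever $a_{\tau,1}-a_{\tau,2}>m$ for one $\tau$. It also holds whenever all the sets of weights are symmetric about $0$, as they are for base changes from $F$. Indeed, negation then permutes the odd gaps, and a fixed gap contains the weight $0$ of $\Pi_m$.

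Write $\epsilon$ for the cyclotomic character, $c$ for complex conjugation, and a bar for reduction modulo a uniformizer.

\begin{theorem}\label{thm:main}
Suppose that $F\neq\Q$ is abelian over $\Q$ and that \eqref{eq:par} holds. Assume Hypothesis~\ref{hyp} on the cohomology of unitary Shimura varieties. Let $p$ be a prime, larger than a constant depending only on the weights, such that:
\begin{itemize}
\item[\rm(i)] $p$ splits completely in $E$, and $\Pi_n,\Pi_m$ are unramified and ordinary above $p$;
\item[\rm(ii)] $V$ is absolutely irreducible, $\Gal_{E(\mu_p)}$ acts absolutely irreducibly on $\bar V_n$ and $\bar V_m$, and some element of it has distinct eigenvalues on $\bar V_n$;
\item[\rm(iii)] there is $g\in\Gal_F\smallsetminus\Gal_E$ such that $1$ is an eigenvalue of $g^2$ on $V_n$ and a simple eigenvalue on $V$, the eigenvalues of $g^2$ on $\bar V_n$ are distinct, and exactly one ordered pair $(x,y)$ of them satisfies $x=\epsilon(g^2)y$;
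\item[\rm(iv)] either $V\not\simeq V^c$, or some element of $\Gal_{E(\mu_{p^\infty})}$ acts by $-1$ on $V_n$ and by $1$ on $V_m$.
\end{itemize}
Then \eqref{eq:BK} holds.
\end{theorem}

Conditions (ii)--(iv) say that the Galois image is large. We check them for symmetric powers in \S\ref{ss:App}.

\begin{cor}\label{cor:main}
Keep the assumptions on $F$ and Hypothesis~\ref{hyp}. Let $f_1,f_2$ be non-CM newforms of any weights $\geq2$, with rational coefficients, which are not twists of one another. Let $\Pi_n$ and $\Pi_m$ be the base changes to $E$ of $\Sym^{n-1}f_1$ and $\Sym^{m-1}f_2$.
\begin{enumerate}
\item The implication \eqref{eq:BK} holds for all but finitely many of the primes which split completely in $E$ and are ordinary for $f_1$ and $f_2$.
\item If both forms have weight $2$ and $m<n$, it holds for all but finitely many primes.
\end{enumerate}
\end{cor}

These results compare with earlier work as follows.
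\begin{enumerate}
\item The case $|n-m|=1$ is proved in \cite{LTXZZ} in minimal weight and by Liu \cite{Liu} for interlacing weights; see also \cite{LTX}. These papers extend the method of Bertolini--Darmon \cite{BD}.
\item The closest work is that of Peng \cite{Peng}, who treats $m=1$ in minimal weight. The idea of inserting the given pair in an endoscopic Gan--Gross--Prasad pair is his. He enlarges the odd factor by a representation obtained from the Burger--Sarnak principle. We enlarge both factors, by a different method.
\item The papers just cited need neither (i) nor that $F$ be abelian, so Theorem~\ref{thm:main} does not contain their results. We use the assumption that $F$ is abelian only through Leopoldt's conjecture.
\item Hypothesis~\ref{hyp} is the one assumed in \cite{LS}. As there, we also use the endoscopic classification for unitary groups \cite{Mok,KMSW}.
\end{enumerate}

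\subsection{Idea of proof}
Any two regular sets of weights can be enlarged until they interlace. We realize the added weights by automorphic inductions $\Sigma_1,\Sigma_2$ of Hecke characters $\chi_1,\chi_2$, and form the pair
\[
\Pi^\flat=\Pi_n\boxplus\Sigma_1,\qquad\Pi=\Pi_m\boxplus\Sigma_2
\]
of degrees $2r$ and $2r+1$. Its central value is the given one times three standard $L$-values. We must make these three values non-zero, and then bound a Selmer group from an endoscopic period.

For the first task, we choose the characters so that the three auxiliary Selmer groups vanish (\S\ref{sec:Twist}), by twisting in the manner of Mazur--Rubin \cite{MR1,MR2}. An Eisenstein congruence then shows that the $L$-values are non-zero (\S\ref{sec:Conv}). This second step is a variant of theorems of Skinner--Urban \cite{SU}, Bella\"iche--Chenevier \cite{BC1} and Wan \cite{Wan}. Their results exclude the weights $\pm\frac12$, which we cannot avoid, so we give a proof.

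For the second task, we prove a form of the first reciprocity law of \cite{LTXZZ} that allows residually reducible representations (\S\ref{sec:Rec}). The Shimura variety of odd rank is kept fixed and has good reduction at the level raising prime. The variety of even rank is a special divisor in it, with isolated singularities. The non-zero period supplies the case of Ihara's lemma that we need, and the vanishing of adjoint Selmer groups replaces an $R=\mathbb T$ theorem. As in work of Nekov\'a\v r \cite{Nek}, we allow errors of bounded $p$-power order throughout.

\subsection{Future work}
We do not treat $F=\Q$, where the Shimura varieties are not proper, or degrees of equal parity. We also do not prove the converse of \eqref{eq:BK}. In rank one, it would be natural to feed similarly enlarged pairs into the Euler system of \cite{LS}.

\section{General set-up}
\subsection{Fields}
Let $p$ be odd and fix $\C\simeq\bar\Q_p$. Coefficients lie in a large finite extension $\Phi$ of $\Q_p(\mu_p)$, with ring of integers $\Or$. We write $h^i$ for $\dim\h^i$.

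Let $K$ be a CM field with real subfield $K^+$. A Hecke character of $K$ is \emph{anticyclotomic} if it is trivial on $\A_{K^+}^\times$. These are the automorphic characters of the norm one torus, which has finitely many global units. So an anticyclotomic character of finite order can be prescribed on the maximal compact subgroups of this torus at finitely many places, at the cost of ramification at one more split place. If the local data have $p$-power order, or order prime to $p$, the same can be arranged globally.

\subsection{Galois representations}\label{ss:Gal}
Let $\Pi$ be an isobaric sum of conjugate self-dual cuspidal representations over $K$. Its \emph{weights} at $\tau$ are the exponents $a$ of the characters $z^a\bar z^{-a}$ in the parameter of $\Pi_\tau$. We call $\Pi$ \emph{regular} if the weights at each $\tau$ are distinct, and either all weights lie in $\Z$ or all lie in $\frac12+\Z$.

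For regular $\Pi$, let $V_\Pi$ be the semisimple Galois representation matching $\Pi$ in the first case and $\Pi\otimes|\cdot|^{1/2}$ in the second. It is de Rham, satisfies local-global compatibility, and is pure of weight $0$, resp.\ $-1$, at every finite place \cite{CH,Car}. We have $V_\Pi^c\simeq V_\Pi^\vee$, resp.\ $V_\Pi^\vee(1)$. In the second case $V_\Pi$ is \emph{conjugate symplectic}: its induction to $\Gal_{K^+}$ is symplectic with multiplier $\epsilon$ \cite{BC2}.

Purity has two standard consequences. If $W$ is pure of weight $-1$, then $\h^1(K_v,W)=0$ for $v\nmid p$. If $W$ is pure of weight $-1$ or $0$, then $\h^1_g(K_v,W)=\h^1_f(K_v,W)$ for all $v$, where $\h^1_g=\h^1$ for $v\nmid p$.

Suppose $p$ splits completely in $K$. For $w\mid p$, let $a_1>\dots>a_k$ be the weights at the embedding attached to $w$. We call $\Pi$ \emph{ordinary} if each $\Pi_w$ is induced from characters $\xi_1,\dots,\xi_k$, possibly ramified, such that every $\xi_i(p)|p|^{-a_i}$ is a unit. Then $V_\Pi|_{\Gal_{K_w}}$ is upper triangular, with decreasing powers of $\epsilon$ on the diagonal up to finitely ramified characters \cite{Ger}.

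\subsection{Cohomology of unitary Shimura varieties}
Fix a real place $\infty_*$ of $F$. Let $\V'$ be a Hermitian space of dimension $N$ with signature $(N-1,1)$ at $\infty_*$ and $(N,0)$ elsewhere. Its Shimura varieties are projective over $E$, because $F\neq\Q$. Let $\Pi$ be a regular parameter for $\U(\V')$, let $\LL$ be the local system with the same weights, and let $\sigma$ be a representation of $\U(\V')(\A_f)$ in the packet of $\Pi$. Denote by $M(\sigma)$ the multiplicity space of $\sigma$ in $\h^{N-1}(\mathrm{Sh}_{\bar E},\LL\otimes\bar\Q_p)(\lfloor N/2\rfloor)$.

\begin{hyp}\label{hyp}
The semisimplification of $M(\sigma)$ embeds in $V_\Pi$. If $\Pi$ is cuspidal, then $M(\sigma)\simeq V_\Pi$.
\end{hyp}

Here we use the Shimura datum which gives $V_\Pi$; the conjugate datum gives $V_\Pi^c$. According to \cite[\S2.4]{LS} and \cite[\S3.2]{LTXZZ}, the hypothesis is expected to follow from work of Kisin--Shin--Zhu.

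\begin{lemma}\label{lem:Mult}
Suppose $\Pi=\Pi'\boxplus\Pi''$ with both summands cuspidal.
\begin{enumerate}
\item The dimension of $M(\sigma)$ is $\deg\Pi'$ or $\deg\Pi''$.
\item Let $\V$ be a totally positive space which differs from $\V'$ only at $\infty_*$ and at a finite place $\q$. Suppose that $\sigma^\q$ extends to an automorphic representation of $\U(\V)$ with parameter $\Pi$. Suppose also that $s=(1_{\Pi'},-1_{\Pi''})$ lies in the identity component of the centralizer of the parameter at $\q$. Then $\dim M(\sigma)=\deg\Pi'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The packet of $\U(N-1,1)$ consists of $N$ discrete series indexed by the weights, and each contributes one dimension to cohomology. The character of the component group attached to the $i$-th one differs from that of the compact form exactly on the $i$-th generator. Its value at $s$ therefore agrees with that of the compact form if and only if the $i$-th weight belongs to $\Pi'$. By the multiplicity formula \cite[Theorem 1.7.1]{KMSW}, a member of the global packet occurs, with multiplicity one, exactly when the product of the local values at $s$ is $1$. Both claims follow.
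\end{proof}

\section{Twisting away Selmer groups}\label{sec:Twist}
In this section $K$ is a CM field in which $p$ splits completely. Let $W$ be a geometric representation of $\Gal_K$ with lattice $T$. Let $\cF_v\subseteq\h^1(K_v,\bar T)$ be the image of $\h^1_f(K_v,T)$, and let $\Sel(\bar T)$ be the resulting Selmer group. Note that it depends on $T$. The dual Selmer structure is the one attached to $T^\vee(1)$, and $\Sel(\bar T)=0$ implies $\h^1_f(K,W)=0$. We have
\begin{equation}\label{eq:dimF}
\dim\cF_v=h^0(K_v,\bar T)+t_v,\qquad t_v=\begin{cases}\dim D_{\mathrm{dR}}(W|_{K_v})/\mathrm{Fil}^0&v\mid p,\\0&v\nmid p.\end{cases}
\end{equation}

\subsection{Parity}
Suppose $W$ is conjugate symplectic and $T^c\simeq T^\vee(1)$. By \cite[Theorem 1.4]{MR1}, the Selmer groups of two conjugate self-dual structures $\cF,\cG$ on $\bar T$ satisfy
\begin{equation}\label{eq:MR}
\dim\Sel_\cF-\dim\Sel_\cG\equiv\sum_{v=ww^c}(\dim\cF_w-\dim\cG_w)+\sum_{v\text{ non-split}}\dim\cF_v/(\cF_v\cap\cG_v)\pmod2,
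\end{equation}
where $v$ runs over the finite places of $K^+$. The \emph{parity} of $W$ is that of $\dim\Sel(\bar T)$. If we twist $T$ by an anticyclotomic character $\psi$ of $p$-power order, then $\bar T$ is unchanged. By \eqref{eq:dimF}, only the non-split places where $\psi$ is non-trivial can alter the parity.

\begin{lemma}\label{lem:Local}
Let $v\nmid p$. Suppose $T$ is unramified at $v$ and Frobenius is trivial on $T/pT$. Let $\psi$ be a ramified character of $\Gal_{K_v}$ of order $p$, also viewed as a homomorphism to $\F_p$. Then the local condition attached to $T\otimes\psi$ is $\psi\otimes\bar T\subseteq\Hom(\Gal_{K_v},\bar T)$. In particular, it meets the unramified classes trivially.
\end{lemma}
\begin{proof}
The rational cohomology of $W\otimes\psi$ vanishes. Hence $\h^1(K_v,T\otimes\psi)=\h^0(K_v,(W/T)\otimes\psi)=(\zeta_p-1)^{-1}T/T$. The coboundary of $t/(\zeta_p-1)$ reduces to $\psi\otimes\bar t$, since $p/(\zeta_p-1)$ is not a unit.
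\end{proof}

\subsection{Simultaneous vanishing}
\begin{prop}\label{prop:Twist}
Let $W_1,\dots,W_k$ have absolutely irreducible reductions, and let $p>1+2\sum\dim W_i$. Suppose that each $W_i$ is either
\begin{itemize}
\item[\rm(a)] conjugate symplectic and of even parity, or
\item[\rm(b)] pure of weight $0$, with $W_i^c\simeq W_i^\vee$ and with no Hodge--Tate weight $0$.
\end{itemize}
Suppose that some $z\in\Gal_{K(\mu_p)}$ of profinite order prime to $p$ acts on each $W_i$ by a root of unity of order greater than $2$. Then, for any finite set $S$ of places, there is an anticyclotomic character $\psi$ with $\psi^p=1$, locally trivial at $S$, such that $\h^1_f(K,W_i\otimes\psi)=0$ for all $i$.
\end{prop}
\begin{proof}
Enlarge $S$ to be $c$-stable and to contain the ramified places and those above $p$. Suppose $\h^1_f(K,W)\neq0$ for some $W=W_i$. It suffices to find a twist which lowers $\dim\Sel(\bar T)$ and raises no $\dim\Sel(\bar T_j)$.

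\emph{Choice of a prime.} In case (a), $\Sel(\bar T)$ contains independent classes $s,s_2$. Let $s'\in\Sel(\bar T^\vee(1))$ be the conjugate of $s_2$. In case (b) we have $t_w+t_{w^c}=\dim W$, so the Euler characteristic formula gives $h^1_f(W)=h^1_f(W^\vee(1))$. Choose any non-zero $s\in\Sel(\bar T)$ and $s'\in\Sel(\bar T^\vee(1))$.

Let $L$ be the field cut out by $\mu_p$ and all the $T_j/pT_j$. It is Galois over $K^+$. The element $z$ is central in $\Gal(L/K)$, so restriction to $L$ is injective on the groups $\h^1$ in question. For $h\in\Gal_L$ write $h^c=chc$. The values $(s(h),s'(h),s(h^c),s'(h^c))$ span
\[
\bar T\oplus\bar T^\vee(1)\oplus\bar T^c\oplus\bar T^{\vee c}(1).
\]
Indeed, $z$ distinguishes $\bar T$ from $\bar T^c$. In case (a) the claim then follows from the independence of $s$ and $s_2$. In case (b) the four summands are pairwise non-isomorphic, because determinants distinguish $\bar T$ from $\bar T(1)$.

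These values form an $\F_p$-vector space and $p\geq5$. So the non-zero quartic $\langle s(h),s'(h)\rangle^2-\langle s(h^c),s'(h^c)\rangle^2$ does not vanish at some $h$. Choose a place $\lambda\notin S$ of degree one with this Frobenius element.

\emph{Choice of a local character.} Let $\phi,\tau$ be a Frobenius lift and a tame generator at $\lambda$. Let $\Sel'$ be the Selmer group with no condition at $\lambda$ and $\lambda^c$. For $u\in\F_p$ consider
\[
M_u:\Sel'\to\bar T\oplus\bar T,\qquad x\mapsto\big(x(\tau)-ux(\phi),\ x(\tau^c)-ux(\phi^c)\big).
\]
Then $\ker M_0=\Sel(\bar T)$. By global reciprocity, for one choice of sign, the functional $(t,t')\mapsto\langle t,s'(\phi)\rangle\pm\langle t',s'(\phi^c)\rangle$ kills the image of $M_0$. It does not kill $(s(\phi),s(\phi^c))$. Hence the generic rank of the pencil $M_u$ exceeds the rank of $M_0$.

The minors of $M_u$ have degree at most $2\dim W$ in $u$, and the same holds for the pencils of the other $W_j$. So there is $u\in\F_p^\times$ for which the rank goes up for $W$ and does not go down for any $W_j$. Define $\psi_\lambda$ by $\phi\mapsto1$, $\tau\mapsto u$.

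\emph{Globalization.} Let $S'=S\cup\{\lambda,\lambda^c\}$. For each non-zero $a\in\h^1(\Gal_{K,S'},\mu_p)$, choose $h\in\Gal_{K(\mu_p)}$ of pro-$p$ order with $a(h)\neq0$, and a place of degree one with Frobenius $zh$. The class $a$ is non-zero at this place, while every $\bar T_j$ has trivial cohomology there and at the conjugate place.

By Poitou--Tate duality, there is $\psi_0:\Gal_K\to\F_p$, unramified outside $S'$ and these places, which is zero at $S$ and restricts to $\psi_\lambda$ at $\lambda$ and to $-\psi_\lambda^c$ at $\lambda^c$. Take $\psi=(\psi_0-\psi_0^c)/2$. By Lemma~\ref{lem:Local}, the Selmer groups of the twists by $\psi$ are the kernels of the maps $M_u$.
\end{proof}

\section{Non-vanishing of standard $L$-values}\label{sec:Conv}
Let $K$ be a CM field in which $p$ splits completely, with $K^+$ abelian of even degree over $\Q$. Let $\Pi$ be a regular, ordinary, cuspidal representation of $\GL_k(\A_K)$ with half-integral weights, and put $W=V_\Pi$. Let $S$ be the set of places of $K^+$ prime to $p$ which divide $2$ or at which $K$ or $\Pi$ ramifies. We assume:
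\begin{equation}\label{eq:ram}
\text{at each place of $K$ above $S$, some element of inertia has no eigenvalue $1$ on $W$.}\tag{ram}
\end{equation}

\begin{theorem}\label{thm:Conv}
If $\h^1_f(K,W)=0$, then $L(\frac12,\Pi)\neq0$.
\end{theorem}

For the rest of the section we suppose that $L(\frac12,\Pi)=0$, and construct a Selmer class.

\subsection{A cusp form}
Let $\mu$ be the central character of $\Pi$ if $k$ is odd, and let $\mu=1$ if $k$ is even. Since $[K^+:\Q]$ is even, there is a totally definite unitary group in $k$ variables which is quasi-split at all finite places. Descend $\Pi\otimes\mu$ to a representation $\pi$ of this group, unramified outside $S$ and $p$. We form theta lifts with both splitting characters equal to $\mu$, and suppress the twist by $\mu$ in parameters and exponents.

\begin{lemma}\label{lem:Theta}
There are an inert place $v_0\notin S$ and a cuspidal representation $\sigma$ of a unitary group in $k+2$ variables such that:
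\begin{enumerate}
\item $\sigma$ has base change $\Pi\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}$ and is unramified outside $S$, $v_0$ and $p$;
\item $\sigma$ is generated by a holomorphic form whose $\rho$-shifted weight at each real place is
\[
(a_1,\dots,a_j,-\tfrac12;\ \tfrac12,a_{j+1},\dots,a_k),
\]
where $a_1>\dots>a_j>0>a_{j+1}>\dots>a_k$ are the weights of $\Pi$ there;
\item at split places, $\sigma_v$ is induced from $\Pi_v\otimes\mathbf1_{\GL_2}$;
\item for $v\in S$, the character $|\cdot|^{-1/2}$ of $K_v^\times$ occurs in the normalized Jacquet module of $\sigma_v$ for the stabilizer of an isotropic line.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $v$, choose a skew-Hermitian space $\mathtt W_v$ of dimension $k$ to which $\pi_v$ lifts. At a real place its signature is $(j,k-j)$ \cite{KV}. The lift to $\mathtt W_v\oplus\mathbb H$ is then non-zero as well, where $\mathbb H$ is the hyperbolic plane. Fix $v_0$. If the $\mathtt W_v$ do not come from a global space, replace $\mathtt W_{v_0}$ by the other space. The tempered unramified representation $\pi_{v_0}$ has no lift in dimension less than $k$. So it still lifts to $\mathtt W_{v_0}\oplus\mathbb H$, by the conservation relation \cite{SZ}.

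We now have a global space $\mathtt W$. The lifts of $\pi$ to smaller members of its Witt tower vanish locally at $v_0$. The lift to $\mathtt W$ vanishes by the Rallis inner product formula \cite{Yam}, since $L(\frac12,\Pi)=0$. Hence the lift $\sigma$ to $\mathtt W\oplus\mathbb H$ is cuspidal.

For $k=1$, this lift is in the stable range and is non-zero. For $k\geq2$, its inner product is a non-zero multiple of $L(\frac32,\Pi)\neq0$ times normalized local integrals \cite[Theorem 1.2]{GQT}. These are non-zero functionals because the local lifts are non-zero. At finite places this is \cite[\S11]{GQT}, and at real places it is Schur orthogonality for a compact group.

Property (1) is the unramified correspondence, (2) is \cite{KV}, and (3) is \cite{Min}. Property (4) follows from (3) if $v$ splits. Otherwise, $\sigma_v$ is the Langlands quotient of the representation induced from $|\cdot|^{1/2}$ and the lift to $\mathtt W_v$ \cite[Theorem 4.3]{AG}, which gives (4).
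\end{proof}

\subsection{An ordinary family}
We use Hida theory for cusp forms on unitary Shimura varieties \cite[Theorem 1.1]{Hida}, \cite[\S7]{EHLS}, passing as usual to the similitude group. The ordinary $p$-adic cusp forms are dual to a finite projective module over the weight algebra. They contain the classical ordinary cusp forms of every weight, and are classical in sufficiently regular weight.

By Lemma~\ref{lem:Theta}(3), the Jacquet module of $\sigma$ at $w\mid p$ contains
\[
(\xi_1,\dots,\xi_j,|\cdot|^{-1/2},|\cdot|^{1/2},\xi_{j+1},\dots,\xi_k).
\]
Dividing each character by $|\cdot|$ to the power given in Lemma~\ref{lem:Theta}(2) gives a character with unit values. This says that the normalized $U_p$-eigenvalues are units, so $\sigma$ contains an ordinary eigenform.

For $v\in S$, take a small level with an Iwahori factorization and adjoin to the Hecke algebra the commuting operators attached to the contracting elements of $K_v^\times$. By Jacquet's lemma, we may take our form to have the eigenvalues given by Lemma~\ref{lem:Theta}(4).

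Let $\mathbf I$ be an irreducible component of the Hecke algebra through the resulting point $x_0$. Call a point \emph{classical} if its weight is algebraic and sufficiently regular. Classical points are Zariski dense, and their residue fields have bounded degree. Their parameters are generic, so their Galois representations are pure of weight $-1$ and satisfy local-global compatibility. The traces interpolate to a pseudocharacter over $\mathbf I$, whose value at $x_0$ is that of $W\oplus1\oplus\epsilon$. Let $\cA$ be the faithful quotient of $\mathbf I[\Gal_K]$. It is finite over $\mathbf I$, and an identity holds in $\cA$ if it holds at a dense set of classical points.

\begin{lemma}\label{lem:Ident}
\begin{enumerate}
\item For $w\mid p$, there are characters $\psi_i:\Gal_{K_w}\to\mathbf I^\times$ such that
\[
(g_1-\psi_1(g_1))\cdots(g_{k+2}-\psi_{k+2}(g_{k+2}))=0\quad\text{in }\cA
\]
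for all $g_i\in\Gal_{K_w}$. At $x_0$ they specialize to the diagonal characters of $W$, with $1,\epsilon$ inserted in this order after the first $j$.
\item At a place above $S$, let $\gamma$ be as in \eqref{eq:ram} and let $Q$ be its characteristic polynomial on $W$. Then $(t-1)Q(\gamma)=0$ in $\cA$ for every $t$ in the inertia group.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part expresses the ordinarity of the classical points.

For the second, the semisimplified action of inertia is constant on $\mathbf I$. So at a classical point, $Q(\gamma)$ maps into the plane on which inertia is unipotent. Suppose the monodromy on this plane is non-zero. Then the corresponding part of the parameter is $\xi_0\otimes S_2$, with $\xi_0$ trivial on $(K^+_v)^\times$. The Jacquet exponent recorded by our Hecke operators is unramified. By Casselman's temperedness criterion it must be $\xi_0|\cdot|^{1/2}$. On $(K_v^+)^\times$ this differs from the value $|\cdot|^{-1/2}$ at $x_0$. Hence such points lie in a proper closed subset.
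\end{proof}

\subsection{Proof of Theorem~\ref{thm:Conv}}
The representation $W\oplus1\oplus\epsilon$ is multiplicity free. So the completion of $\cA$ at $x_0$ is a generalized matrix algebra \cite[Theorem 1.4.4]{BC1}. Let $e$ be an idempotent attached to the trivial character, and let $P$ be the fibre of $\cA e$ at $x_0$. The trivial character is the unique irreducible quotient of $P$, and it occurs in $P$ once.

Suppose $\dim P=1$. By Nakayama's lemma, the pseudocharacter then has a one-dimensional summand $\Psi$, defined over a finite extension of $\mathbf I$, which is trivial at a point above $x_0$. At classical points $\Psi$ is an algebraic Hecke character of weight $-1$. So $\Psi\Psi^c\epsilon^{-1}$ has finite order there, and this order is bounded. By density it has finite order at $x_0$, which is false.

Thus $P$ has a quotient $\mathcal E$ which is a non-split extension of $1$ by either $\epsilon$ or a summand $W'$ of $W$. By Lemma~\ref{lem:Ident}(1), at each $w\mid p$ the module $\mathcal E$ has a filtration whose characters occur in the order given there.

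Suppose $\mathcal E$ is an extension of $1$ by $\epsilon$. It splits at every $w\mid p$, since $1$ precedes $\epsilon$. By Lemma~\ref{lem:Ident}(2) it is unramified outside $v_0$ and $p$. By Kummer theory it is therefore given by
\[
x\in\Or_K[1/v_0]^\times\otimes\bar\Q_p=\Or_{K^+}[1/v_0]^\times\otimes\bar\Q_p
\]
with all $p$-adic logarithms zero. The logarithm of the norm shows that $x$ has valuation zero at $v_0$. Leopoldt's conjecture for the abelian field $K^+$ \cite{Bru} now gives $x=0$, a contradiction.

So $\mathcal E$ gives a non-zero class in $\h^1(K,W')\subseteq\h^1(K,W)$. At $w\mid p$ it comes from the subrepresentation $W_w^+$ formed by the first $j$ characters. Since $\mathrm{Fil}^0D_{\mathrm{dR}}(W_w^+)=0$, the class is de Rham. By purity it lies in $\h^1_f(K,W)$. \qed

\section{An endoscopic reciprocity law}\label{sec:Rec}
This section does not use the previous two. Here $F\neq\Q$ is any totally real field, and $p$ need not be ordinary or split. We assume Hypothesis~\ref{hyp}.

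\subsection{Statement}
Let $\Pi^\flat=\Pi_n\boxplus\Sigma_1$ and $\Pi=\Pi_m\boxplus\Sigma_2$ be regular of degrees $2r$ and $2r+1$, with $\Sigma_1,\Sigma_2$ cuspidal. We allow $\Sigma_1$ to be absent.

\begin{assumption}\label{ass}
\begin{enumerate}[label=(\alph*)]
\item At each $\tau$ the weights of $\Pi$ and $\Pi^\flat$ alternate, and $L(\frac12,\Pi^\flat\times\Pi^\vee)\neq0$.
\item $V_m$ and $V_{\Sigma_2}$ are absolutely irreducible.
\item $V_n$ and $V_{\Sigma_1}$ have different dimensions, have absolutely irreducible reductions, and are absolutely irreducible over $E(\mu_{p^\infty})$. Moreover, $\h^1_f(E,\Hom(V_n,V_{\Sigma_1}))=0$.
\item Some element of $\Gal_{E(\mu_p)}$ has distinct eigenvalues on $\bar V_{\Pi^\flat}$.
\end{enumerate}
\end{assumption}

\begin{definition}\label{def:Adm}
An element $g\in\Gal_F\smallsetminus\Gal_E$, with $u=\epsilon(g)$, is \emph{admissible} if:
\begin{itemize}
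\item $1$ is an eigenvalue of $g^2$ on $V_n$, a simple eigenvalue on $V$, and not an eigenvalue on $V_{\Sigma_2}$;
\item the eigenvalues of $g^2$ on $\bar V_{\Pi^\flat}$ are distinct, and exactly one ordered pair $(x,y)$ of them has $x=u^2y$.
\end{itemize}
\end{definition}

The second condition forces $\bar u^2\neq1$. The eigenvalues on $V_n$ and on $V$ are stable under $x\mapsto u^2/x$. So the distinguished pair is $(\bar u^2,1)$, and $u^2$ is also a simple eigenvalue on $V$.

\begin{theorem}\label{thm:Rec}
Under Assumption~\ref{ass}, we have $s(g^2)\in(g^2-1)V^\vee(1)$ for every admissible $g$ and every $s\in\h^1_f(E,V^\vee(1))$.
\end{theorem}

\subsection{Periods and Shimura varieties}\label{ss:Fixed}
By the endoscopic Gan--Gross--Prasad conjecture \cite[Theorem 1.1.5.1]{BCZ}, there are Hermitian spaces $\V=\V^\flat\oplus Ee$, with $e$ of norm $1$, and cuspidal representations $\pi,\pi^\flat$ with parameters $\Pi,\Pi^\flat$, such that restriction of forms induces a non-zero map $\pi\to\pi^\flat$. The weights interlace, and a tempered packet has only one distinguished member \cite{BP}. Hence $\V$ is totally positive.

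The map $\pi_f\to\pi^\flat_f$ is surjective. So we can choose neat levels $K^\flat\subseteq K$ such that $\pi_f^K\to(\pi_f^\flat)^{K^\flat}\neq0$ is surjective. Fix lattices in the two algebraic coefficient representations, and non-zero branching maps between them in both directions. Let $A$ and $A^\flat$ be the resulting $\Or$-modules of algebraic automorphic forms. We have restriction and push-forward maps
\[
\iota^*:A\to A^\flat,\qquad\iota_*:A^\flat\to A.
\]
By adjunction,
\begin{equation}\label{eq:Inj}
\iota_*\text{ followed by projection to the $\pi$-part is injective on }A^\flat[\pi^\flat].
\end{equation}
Fix $f_0\in A[\pi]$ and a functional $\varphi:A^\flat\to\Or$, factoring through the $\pi^\flat$-part, with $\varphi(\iota^*f_0)\neq0$. Fix an integral Hecke operator $\mathtt e$ acting on $A^\flat$ as a non-zero multiple of the projector to that part.

Let $S$ be a finite set of places outside which all our data are unramified, containing those above $2p$. Fix an admissible $g$. Let $\q$ run through a sequence of primes of $F$ of degree one whose arithmetic Frobenius elements tend to $g$ in $\Gal_{F,S}$. They are inert in $E$. We may assume that $q=\#\Or_F/\q$ is unramified in $E$ and lies below no place of $S$, and we discard finitely many $\q$ when convenient. Note that $q\to u$, so $p\nmid q^2-1$. \emph{Bounded} will mean bounded independently of $\q$.

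Let $\V'^\flat$ be the space obtained from $\V^\flat$ by making it non-split at $\q$ and of signature $(2r-1,1)$ at $\infty_*$. Put $\V'=\V'^\flat\oplus Ee$. Choose a lattice in $\V'_\q$ which contains $e$ and is self-dual for $q$ times the Hermitian form. Let $X$ be the Shimura variety of $\V'$, with level $K$ away from $\q$ and the stabilizer of this lattice at $\q$. Let $Z$ be that of $\V'^\flat$, with level $K^\flat$ away from $\q$ and the stabilizer of the lattice and of $e$ at $\q$. We get a finite map $\iota:Z\to X$ of varieties of dimensions $2r-1$ and $2r$, with $\Or$-local systems $\LL^\flat$ and $\LL$. A bar over a variety denotes base change to $\bar E$.

Hermitian spaces of the same odd dimension and signatures are similar. In odd dimension, local similitudes act on the unitary group by inner automorphisms. Hence \emph{$X$, with its local system and Hecke action, does not depend on $\q$.}

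By Lemma~\ref{lem:Mult}(2) and Assumption~\ref{ass}(b), $M(\pi_f)\simeq V_m$. Fix lattices $T_m,T_n$ in $V_m,V_n$, and put $T=\Hom(T_m,T_n)$. Fix a Hecke operator $\mathtt f$ which acts on $\h^{2r}(\bar X,\LL)$ as a non-zero multiple of the $\pi_f$-projector and kills the other degrees. By the Hochschild--Serre spectral sequence, there are finitely many classes
\[
\xi_i\in\mathtt f\,\h^{2r}_{\mathrm{cont}}(X,\LL(r)\otimes T_m^\vee)
\]
such that the induced map $\bigoplus_iT_m\to\h^{2r}(\bar X,\LL(r))[\pi_f]$ has finite cokernel. Enlarge $S$ so that $\mathtt e$ and $\mathtt f$ are supported in it.

\subsection{The Galois module}
Let $\m$ be the maximal ideal attached to $\pi^\flat$ in the spherical Hecke algebra at the split places outside $S$ and $q$. By Assumption~\ref{ass}(d), there is a split place of norm $1$ modulo $p$ at which the residual Satake parameters are distinct. By \cite{CS}, in the form \cite[Appendix D.1]{LTXZZ}, the mod $p$ cohomology localized at $\m$ is then concentrated in the middle degree. The same follows with coefficients, by shrinking the level at $p$ and using duality. Thus the only non-zero localized cohomology group of $\bar Z$ is
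\[
H=\h^{2r-1}(\bar Z,\LL^\flat(r))_\m,
\]
and it is torsion free. Restricting the $\xi_i$ to $Z$ gives classes $\kappa_i\in\h^1(E,\Hom(T_m,H))$.

Let $I$ be the inertia group at $\q$, let $\tau\in I$ generate its pro-$p$ quotient, and let $\phi$ be a Frobenius lift over $E_\q$.

\begin{lemma}\label{lem:Param}
Let $\sigma$ be an automorphic representation of $\U(\V^\flat)$ or $\U(\V'^\flat)$ with the weights of $\Pi^\flat$, belonging to $\m$. Its parameter is either cuspidal or a sum of two cuspidal representations lifting $\bar V_n$ and $\bar V_{\Sigma_1}$. On its Galois representation $V_\sigma$, the group $I$ acts unipotently. The operator $\tau-1$ maps the $\phi$-eigenline lifting $1$ into the one lifting $\bar u^2$, and kills the others.
\end{lemma}
\begin{proof}
The first claim holds because the residual constituents have different dimensions. Since $\bar V_\sigma$ is unramified, $I$ acts through its pro-$p$ quotient. Suppose $\tau$ has an eigenvalue $\zeta\neq1$. Then $\phi$ cyclically permutes the generalized eigenspaces for the $\zeta^{q^{2i}}$, whose number $k$ satisfies $\bar u^{2k}=1$. The eigenvalues of $\phi$ on their sum are stable under $\mu_k$. This produces at least two residual pairs with ratio $\bar u^2$, contrary to Definition~\ref{def:Adm}. The last claim follows from $\phi\tau\phi^{-1}=\tau^{q^2}$.
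\end{proof}

Let $\mathbb T$ be the image of the Hecke algebra in $\End(H)$. Let $\cA$ be the image of $\mathbb T[\Gal_E]$ in $\prod\End(V_\sigma)$, where $\sigma$ runs over the constituents of $H$. By Hypothesis~\ref{hyp} and Lemma~\ref{lem:Mult}(1), each $M(\sigma)$ is a summand of $V_\sigma$. So $H$ is a module over the Cayley--Hamilton algebra $\cA$.

Let $e_0,e_1\in\mathbb T[\phi]$ be the idempotents for the residual eigenvalues $1,\bar u^2$. They have trace one and both belong to the block of $\bar V_n$. Hence they are conjugate, and $e_1\cA e_0$ is free of rank one over $\mathbb T$ \cite[\S1.4]{BC1}. Since $\tau-1\in e_1\cA e_0$, there is $\nu\in\mathbb T$ with
\begin{equation}\label{eq:nu}
\tau-1\in\nu\cA,\qquad\h^1(I,H)=H/(\tau-1)H=(e_1H/\nu e_1H)\oplus(1-e_1)H.
\end{equation}

\subsection{The special fibre}
Let $\breve E$ be the completed maximal unramified extension of $E_\q$. Over its ring of integers, $X$ has a smooth projective model $\cX$ \cite{RSZ}. The map $\iota$ extends to a finite unramified map $\cZ\to\cX$, where $\cZ$ is a Kudla--Rapoport divisor. Along their supersingular loci, $\cX$ and $\cZ$ are uniformized, Hecke equivariantly, by
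\[
\U(\V)(F)\backslash\mathcal N\times\U(\V)(\A_f^\q)/K^\q\quad\text{and}\quad\U(\V^\flat)(F)\backslash\cZ(e)\times\U(\V^\flat)(\A_f^\q)/K^{\flat,\q}
\]
\cite[\S13]{LZ}. Here $\mathcal N$ is the unitary Rapoport--Zink space, and $e$ has valuation one for the rescaled form. We use the following facts.
\begin{enumerate}[label=(G\arabic*)]
\item The components of $\mathcal N^{\mathrm{red}}$ are smooth projective varieties $D_\Lambda$ of dimension $r$, indexed by the self-dual lattices $\Lambda\subset\V_\q$ \cite{VW}. If $e\in\Lambda$, then $D_\Lambda\subset\cZ(e)$ \cite{KR}. Such $\Lambda$ correspond to the self-dual lattices of $\V^\flat_\q$.
\item The intersection numbers of the $D_\Lambda$ define a spherical Hecke operator $\mathtt T_\q$. On the Satake parameter $\{1,\beta_1^{\pm1},\dots,\beta_r^{\pm1}\}$, its eigenvalue is $\prod_j(\beta_j+\beta_j^{-1}-2)$, up to a sign and a power of $q$ \cite{XZ}, \cite[Appendix B.4]{LTXZZ}.
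\item $\cZ(e)$ is regular, and is smooth outside a discrete set of points. These points form one $\U(\V_\q^\flat)$-orbit, whose stabilizer $K^\circ$ is hyperspecial. A blow-up centred at them has a normal crossings special fibre. Its exceptional divisors are copies of $\mathbb P^{2r-1}$ of multiplicity $q+1$, which meet the rest of the fibre in the Fermat hypersurface of degree $q+1$. This combines \cite[\S1]{LRZ} with the description of the balloon and link strata in \cite[\S5.2]{LTXZZ}.
\item The primitive middle cohomology $\Omega$ of this Fermat hypersurface is a non-trivial irreducible representation of $\U_{2r}(\F_q)$. Its Borel-fixed vectors form a line, which is fixed by the Siegel parabolic subgroup \cite[Appendix C.2]{LTXZZ}.
\end{enumerate}

The scheme $\cZ$ is also smooth at non-supersingular points. Indeed, let $x$ be the special homomorphism, and let $1_0,1_1$ be the standard basis of the Dieudonn\'e module of its source, with $1_0$ spanning the Hodge filtration. By Grothendieck--Messing theory, $\cZ$ is cut out by asking that the Hodge hyperplane contain $x(1_0)$. This is a smooth condition unless $q$ divides $x(1_0)$. In that case $x(1_0)/q$ and $x(1_1)$ span an orthogonal summand of signature $(1,0)$. Its complement has signature $(0,2r)$, so the point is supersingular.

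Write $\cX_s,\cZ_s$ for the special fibres. From now on we omit the coefficients $\LL(r)$ and $\LL^\flat(r)$, and put $Y=\h^{2r}_{\cZ_s}(\cZ)$. By (G1), the cycle classes of the $D_\Lambda$ and integration over them give maps
\[
A\xrightarrow{\gamma}\h^{2r}(\cX_s)\xrightarrow{\beta}A,\qquad A^\flat\xrightarrow{\gamma^\flat}Y\longrightarrow\h^{2r}(\cZ_s)\xrightarrow{\beta^\flat}A^\flat.
\]
There is also a push-forward $\iota_*:Y\to\h^{2r}(\cX_s)$. By (G1) and (G2),
\begin{equation}\label{eq:Compat}
\beta\gamma=\mathtt T_\q,\qquad\beta^\flat\iota^*=\iota^*\beta,\qquad\iota_*\gamma^\flat=\gamma\iota_*.
\end{equation}
Admissibility implies that $1$ is a simple eigenvalue of $g^2$ on $V_\Pi$. So the eigenvalue $\mathtt T_\q(\pi)$ has bounded valuation.

Let $\Psi$ be the part of the nearby cycles on $\cZ_s$ on which $I$ acts through its pro-$p$ quotient. By (G3) and $p\nmid q+1$, its stalk at a singular point is the cohomology of the complement of the Fermat hypersurface. So the vanishing cycles sit in degree $2r-1$. Their global sections form a module $\Xi$ of automorphic forms on $\U(\V^\flat)$ with $K^\circ$-type $\Omega$ at $\q$. Apply the octahedral axiom to the factorization $\tau-1=\var\circ\,\mathrm{can}$ on $\Psi$. It factors the map $Y\to\h^{2r}(\cZ_s)$ through a map $\delta:Y\to\Xi$. Since $\h^{2r-2}(\bar Z)_\m=0$, it also gives an exact sequence
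\begin{equation}\label{eq:Var}
0\to Y_\m\xrightarrow{\delta}\Xi_\m\xrightarrow{\var}H.
\end{equation}

\begin{lemma}\label{lem:R}
The composite $A^\flat\to Y\to\h^{2r}(\cZ_s)\to A^\flat$ is a spherical Hecke operator $\mathtt R_\q$, and $\mathtt R_\q(\pi^\flat)\to0$ along our sequence of primes.
\end{lemma}
\begin{proof}
The maps $A^\flat\to\Xi\to A^\flat$ are sums of contributions from pairs consisting of a singular point and a $D_\Lambda$ through it. Each contribution depends only on the complete local ring and the branch of $D_\Lambda$. By uniformization, the two maps therefore come from $\U(\V^\flat_\q)$-equivariant maps between the compact inductions of $(K_\q^\flat,1)$ and $(K^\circ,\Omega)$. Their composite is a spherical Hecke operator. Its Satake transform lies in $\Z_p[\alpha_1^{\pm1},\dots,\alpha_r^{\pm1}]$.

When $\alpha_1=q$, the spherical vector lies in a representation induced from unramified characters and the trivial representation of $\U(1,1)$. This representation does not contain $\Omega$. Otherwise the line in (G4) would be fixed by this $\U(1,1)$ and by the Siegel parabolic subgroup, which together generate $\U_{2r}(\F_q)$. So the Satake transform is divisible by $\alpha_1-q$.

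The eigenvalues of $\phi$ on $V_{\Pi^\flat}$ are the $q\alpha_i^{\pm1}$, and one of them tends to $1$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:Span}
We have $\mathtt e\,Y_\m\otimes\Phi=\gamma^\flat(A^\flat[\pi^\flat])\otimes\Phi$.
\end{lemma}
\begin{proof}
Let $\sigma$ occur in $\Xi_\m$, and let $d$ be the dimension of the invariants of $\sigma_f^\q$ under $K^{\flat,\q}$. By (G4), $\sigma_\q$ is a constituent of an unramified principal series, and this series contains $\Omega$ once. So the $\sigma^\q$-part of $\Xi_\m$ has rank at most $d$.

Suppose $V_\sigma$ is ramified at $\q$. By Lemma~\ref{lem:Param}, the local parameter is $S_2$ plus distinct unramified characters, none of them conjugate self-dual. The member $\sigma'_\q$ of its packet on the non-split group is induced from unramified characters and the trivial representation of the compact $\U(2)$. By the Iwasawa decomposition, it has a vector fixed by the stabilizer of an almost self-dual lattice. This stabilizer contains the level of $Z$.

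By Hypothesis~\ref{hyp} and Lemma~\ref{lem:Mult}(2), $M(\sigma_f^\q\otimes\sigma'_\q)$ contains the ramified constituent of $V_\sigma$. So $\tau-1$ has rank at least $d$ on the $\sigma^\q$-part of $H$. Since $\tau-1=\var\circ\,\mathrm{can}$, the map $\var$ is injective on the $\sigma^\q$-part of $\Xi_\m$. By \eqref{eq:Var}, $\sigma^\q$ does not occur in $Y_\m$.

Suppose instead that $V_\sigma$ is unramified at $\q$. Its Satake parameters are distinct, so the local packet is a single spherical representation and $\sigma$ occurs in $A^\flat$. Hence $\mathtt e$ kills its contribution unless $\sigma=\pi^\flat$. It follows that the left side of the lemma has dimension at most the rank of $A^\flat[\pi^\flat]$. Finally, $\gamma^\flat$ is injective on $A^\flat[\pi^\flat]$, by \eqref{eq:Inj} and the relation $\beta\iota_*\gamma^\flat=\mathtt T_\q\iota_*$.
\end{proof}

\begin{prop}\label{prop:Sing}
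There are integers $M=M(\q)\to\infty$ with the following property. Let $C$ be the image of $\h^{2r}(\cZ_s)_\m$ in $\h^{2r}(Z_{\breve E})_\m=\h^1(I,H)$. Then $\lambda=\varphi\circ\beta^\flat$ induces a map $C\to\Or/p^M$. Moreover, for some $i$ and some $t\in T_m$, the class $\kappa_i(\tau)(t)$ lies in $C$ and its image under $\lambda$ has bounded valuation.
\end{prop}
\begin{proof}
By the localization sequence, $C$ is the cokernel of $Y_\m\to\h^{2r}(\cZ_s)_\m$. Let $y\in Y_\m$. By Lemma~\ref{lem:Span}, $\mathtt ey=\gamma^\flat(f)$ for some $f\in A^\flat[\pi^\flat]\otimes\Phi$. The element $\mathtt T_\q\iota_*f=\beta\iota_*(\mathtt ey)$ lies in the fixed lattice $A$. By \eqref{eq:Inj} and the bound on $\mathtt T_\q(\pi)$, the denominator of $f$ is bounded. Now $\lambda(\mathtt ey)=\mathtt R_\q(\pi^\flat)\varphi(f)$, and $\lambda\circ\mathtt e$ is a fixed non-zero multiple of $\lambda$. So Lemma~\ref{lem:R} gives $\lambda(Y_\m)\subseteq p^M\Or$ with $M\to\infty$.

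For $t\in T_m$, the class $\xi_i(t)\in\h^{2r}(X_{\breve E})$ has zero residue, because $\mathtt f$ kills $\h^{2r-1}(\cX_s)$. It therefore comes from $\h^{2r}(\cX)=\h^{2r}(\cX_s)$. Hence its restriction $\kappa_i(\tau)(t)$ lies in $C$. We can write $p^a\gamma(f_0)=\sum_i\xi_i(t_i)$ with $a$ bounded. By \eqref{eq:Compat},
\[
\sum_i\lambda\big(\kappa_i(\tau)(t_i)\big)=p^a\,\mathtt T_\q(\pi)\,\varphi(\iota^*f_0),
\]
and the right side has bounded valuation.
\end{proof}

\subsection{Rigidity}
The weights and the level at $p$ do not depend on $\q$. So for each $w\mid p$, the representations $V_{\Pi^\flat}$, $V_m$ and all the $V_\sigma$ become semistable over one finite extension of $E_w$, with bounded Hodge--Tate weights. Fix such extensions and a large interval of weights. Call a finite Galois module \emph{good} if, over each of these extensions, it is a subquotient of a lattice in a semistable representation with weights in this interval. By a theorem of T.~Liu \cite{TLiu}, a lattice whose finite quotients are all good spans a de Rham representation.

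By \cite[\S2.5]{WWE}, there is a universal Cayley--Hamilton algebra $\cB$ for $\Gal_{E,S}$ with good finite quotients and with conjugate self-dual determinant lifting that of $\bar V_{\Pi^\flat}$. It is finite over its Noetherian ring of scalars $R$. Let $\p\subset R$ be the prime ideal of $V_{\Pi^\flat}$, and let $T'$ be a lattice in $V_{\Sigma_1}$.

\begin{lemma}\label{lem:Rigid}
Some $\mathtt t\in R\smallsetminus\p$ kills the kernel of the surjection $\cB\to\End(T_n)\times\End(T')$.
\end{lemma}
\begin{proof}
We must show that the map is an isomorphism after localizing at $\p$. The algebra $\cB$ is a generalized matrix algebra. A non-zero functional on the fibre at $\p$ of an off-diagonal block gives a non-split extension between $V_n$ and $V_{\Sigma_1}$ \cite[Theorem 1.5.5]{BC1}. This extension is de Rham, so by purity its class lies in $\h^1_f$. Assumption~\ref{ass}(c) and its conjugate rule this out. Hence $\cB_\p$ is a product of matrix algebras over $R_\p$.

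A tangent vector of $R_\p$ now gives conjugate self-dual de Rham deformations of $V_n$ and $V_{\Sigma_1}$. Thorne \cite[Theorem A]{Tho} proved that the polarized adjoint Selmer group of a regular cuspidal representation vanishes when the Galois representation is irreducible over $E(\mu_{p^\infty})$. So both deformations are trivial. Since $R$ is topologically generated by the coefficients of characteristic polynomials, $R_\p=\Phi$.
\end{proof}

\begin{prop}\label{prop:Class}
For each $\q$ there is a class $\kappa_\q\in\h^1(E,T/p^M)$, unramified outside $S$ and $\q$, whose associated extension is good, and such that $\kappa_\q(\tau)$ has bounded valuation.
\end{prop}
\begin{proof}
Take $i$ and $t$ from Proposition~\ref{prop:Sing}, and let $x\in\h^1(I,H)$ be the class of $\kappa_i(\tau)(t)$. The representation $\Hom(T_m,H)\otimes\Phi$ is pure of weight $-1$. So $\kappa_i$ is locally torsion away from $p$. It follows that $\kappa_i$ is unramified outside $S$ and $\q$, and, by \eqref{eq:nu}, that $x\in e_1H/\nu e_1H$.

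By \eqref{eq:nu} again, $\cA/(\nu,p^M)$ is unramified at $\q$. So $H'=H/(\nu,p^M)H$ is a $\cB$-module. Extend $\lambda$ linearly from $C$ to $\h^1(I,H)$, which is possible since $\Or/p^M$ is self-injective and we may view the values in $\Phi/\Or$. More precisely, if $x$ generates the Hecke submodule $C_0$, then $\lambda$ is a Hecke eigenfunctional on $C_0$ with the eigenvalues of $\pi^\flat$. The module $e_1H/\nu e_1H$ is finite, because every $V_\sigma$ occurring in $H$ is ramified at the non-split place $\q$. Choose $M'\geq M$ such that $p^{M'}$ kills it, and from now on let $H'=H/(\nu,p^{M'})H$. This is again a $\cB$-module, and $e_1H'=e_1H/\nu e_1H$.

The Hecke operators have dense image in $R$. So $\lambda(\mathtt tx)=(\mathtt t\bmod\p)\lambda(x)$, and the order of $\mathtt tx$ is at least $p^{M-a}$ with $a$ bounded. By Lemma~\ref{lem:Rigid}, $\mathtt tH'$ is a module over $\End(T_n)\times\End(T')$. Its first factor has the form $T_n\otimes D$ for a finite $\Or$-module $D$, and it contains $\mathtt tx$.

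The extended functional gives a map $\ell:e_1H'\to\Phi/\Or$, $h\mapsto\lambda(\mathtt th)$, which factors through $e_1(T_n\otimes D)\simeq D$. Write its image as $\Or/\varpi^N$, where $\varpi$ is a uniformizer. We obtain a surjective Galois map
\[
H\to T_n\otimes D\to T_n/\varpi^N,
\]
under which $\kappa_i(\tau)(t)$ has order at least $p^{M-a}$. Let $\kappa\in\h^1(E,T/\varpi^N)$ be the image of $\kappa_i$.

By the K\"unneth formula, $\kappa_i$ is rationally a component of the Abel--Jacobi image of a null-homologous Hecke translate of the graph of $\iota$. The associated extension is thus obtained from the cohomology of an open subvariety of $X\times Z$, and is de Rham \cite{DLLZ}. A de Rham extension of semistable representations is semistable \cite{Ber}. So the extension attached to $\kappa$ is good.

It remains to pass from a large order of $\kappa(\tau)$ to a bounded valuation. We use global duality for the Selmer structure defined by goodness at $p$, no condition at the other places of $S$, and the unramified condition elsewhere. Let $\mathcal S_k$ be the group of classes in $\h^1(E,T/\varpi^k)$ satisfying these conditions away from $\q$. The element $\kappa(\tau)$ lies in $(T/\varpi^N)^{\phi=q^2}$. Since $u^2$ is a simple eigenvalue of $g^2$ on $V$, this group is cyclic up to bounded error. Its order differs by a bounded factor from the smaller of $\varpi^N$ and $\alpha_1-q$, in the notation of Lemma~\ref{lem:R}. The proof of Proposition~\ref{prop:Sing} allows us to take $p^M$ within a bounded factor of $\alpha_1-q$.

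We claim that $\varpi^N$ also divides $\alpha_1-q$. On each $V_\sigma$ occurring in $H$, the local parameter at $\q$ contains $S_2$. So $\phi$ acts on $e_0H$ as the identity. It acts on $e_0T_n$ by $q/\alpha_1$. As $H\to T_n/\varpi^N$ is surjective, the claim follows. Hence $\varpi^N$ and $p^M$ differ by a bounded factor, and $\kappa\in\mathcal S_N$ has $\kappa(\tau)$ of bounded valuation. After decreasing $M$ by a bounded amount, we may take $\kappa_\q=\kappa\bmod p^M$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Rec}}
Scale $s$ so that it lies in $\h^1(E,T^\vee(1))$ and is locally trivial at the places of $S$ prime to $p$. By global reciprocity,
\[
\langle\kappa_\q,s\rangle_\q+\sum_{w\mid p}\langle\kappa_\q,s\rangle_w=0\quad\text{in }\Or/p^M.
\]
Pass to a subsequence along which the localizations of $\kappa_\q$ above $p$ converge, and $\kappa_\q(\tau)$ converges to some $x\in T$. The limits above $p$ are de Rham, so they lie in $\h^1_f$ and pair trivially with $s$.

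By Proposition~\ref{prop:Class}, $x\neq0$. The relation $\phi\tau\phi^{-1}=\tau^{q^2}$ gives $g^2x=u^2x$. The term at $\q$ is a unit times $\langle\kappa_\q(\tau),s(\phi)\rangle$, so in the limit $\langle x,s(g^2)\rangle=0$. Since $u^2$ is a simple eigenvalue on $V$, the annihilator of $x$ is $(g^2-1)V^\vee(1)$. \qed

\section{Proof of the main theorem}
We now assume the hypotheses of Theorem~\ref{thm:main}, and that $L(\frac12,\Pi_n\times\Pi_m^\vee)\neq0$.

\subsection{Adding weights}
Fix an integer $r>n$ which exceeds the absolute value of every weight by at least $1$. Put $d_1=2r-n$ and $d_2=2r+1-m$. Both are positive and even, and $d_1>n$. We take the constant in Theorem~\ref{thm:main} to be $6r+1$.

\begin{lemma}\label{lem:Pad}
At each $\tau$ one can add $d_1$ half-integers to the weights of $\Pi_n$ and $d_2$ integers to the weights of $\Pi_m$, so that the two enlarged sets alternate and the total number of added integers lying in odd gaps is even.
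\end{lemma}
\begin{proof}
Start with all the half-integers and all the integers in $[-r,r]$. Suppose the second alternative in \eqref{eq:par} fails. Then the added integers in odd gaps correspond to the odd gaps with no weight of $\Pi_m$, so their number is even.

Otherwise, if the number is odd, remove an added integer $b$ from an odd gap containing at least two integers. Remove also one of $b\pm\frac12$ which is interior to the gap, and add $r+\frac12$ and $r+1$ at the same $\tau$.
\end{proof}

\subsection{Auxiliary characters}\label{ss:Aux}
Let $S_0$ consist of the places of $F$ which divide $2$ or at which $E$, $\Pi_n$ or $\Pi_m$ ramifies. All auxiliary primes below are distinct and prime to $p$ and $S_0$. For $i=1,2$, choose a prime $\ell_i$ which splits completely in $E(\mu_{2d_i},p^{1/d_i})$. Let $L_i$ be the real cyclic field of degree $d_i$ and conductor $\ell_i$, and put $K_i=EL_i$. Then $p$ splits completely in $K_1K_2$. The real subfields of $K_1$, $K_2$ and $K_1K_2$ are abelian of even degree.

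Let $\chi_i$ be a conjugate self-dual Hecke character of $K_i$ whose weights above each $\tau$ are those added in Lemma~\ref{lem:Pad}, half-integral for $i=1$ and integral for $i=2$. Its automorphic induction $\Sigma_i$ to $E$ is regular and cuspidal. We also write $\chi_i$ for $V_{\chi_i}$, and consider
\[
W_0=V_n^\vee\otimes\chi_1,\quad W_1=V_m^\vee\otimes\chi_1\quad\text{over }K_1;\qquad W_2=V_n\otimes\chi_2^{-1},\quad W_3=V_{\Sigma_1}\otimes\chi_2^{-1}\quad\text{over }K_2.
\]
Note that $W_3$ is induced from the character $\chi_1\chi_2^{-1}$ of $K_1K_2$. We now modify the $\chi_i$ by anticyclotomic characters of finite order.

\emph{Step 1: ramification.} Let $K^0$ be the subfield of index two in $K_2$ containing $E$, and let $\eta$ be the quadratic character of $K_2/K^0$. Extend the quadratic Hecke character of $K_2^+/K^{0,+}$ to a Hecke character $\theta$ of $K^0$ of $2$-power order. Then $\theta\theta^c=\eta$, and $\theta|_{K_2}$ is anticyclotomic. Arrange that $\bar\chi_2=\bar\theta|_{K_2}$.

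Next, multiply both $\chi_2$ and $\theta$ by an anticyclotomic character of $E$ of order prime to $p$. Take it highly ramified at $S_0$, and at all places prime to $p$ where $\chi_2$ or $\theta$ ramifies. Take it also to be ramified, to order greater than $2$, above a new split prime $r_0$.

Make $\chi_1$ still more highly ramified at $S_0$. Finally, choose new primes $r_1,r_2$ which split completely in $K_1K_2$. Make $\chi_i$ ramified at exactly one conjugate pair of places above $r_i$. For $i=1$, take the order on inertia to be prime to $p$ and greater than $6r+6$. For $i=2$, use a character of $p$-power order which ramifies only at split places. No other ramification will be introduced above $r_0r_1r_2$.

After these changes, $W_1$, $W_2$ and $\chi_1\chi_2^{-1}$ satisfy \eqref{eq:ram}. Indeed, above $S_0$ some element of wild inertia acts by a non-trivial scalar of order prime to $p$, and elsewhere inertia acts by scalars. Twists of $p$-power order preserve this. At each non-split place, either $W_2$ is unramified or $\bar W_2$ has trivial cohomology.

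The ramification above $r_1$ shows that $\bar V_{\Sigma_1}$ is absolutely irreducible over $K_2(\mu_{p^\infty})$. By (ii) and the ramification of $K_i$ at $\ell_i$, all four $\bar W_j$ are absolutely irreducible.

\emph{Step 2: the parity of $W_2$ is even.} Put $N=\bar V_n\otimes\bar\theta^{-1}$, a representation of $\Gal_{K^0}$. Then $N\otimes\eta\simeq N^\vee(1)^c$. For one place $w$ in each conjugate pair above $p$, choose a subspace of $\h^1(K^0_w,N)$ of dimension $h^0+n/2$. At $w^c$ take its orthogonal complement, which also has dimension $h^0+n/2$. Elsewhere take the unramified classes.

Over $K_2$ this gives a conjugate self-dual structure $\cG$ on $\bar W_2$. Its Selmer group is the direct sum of the Selmer group of $N$ and the conjugate of the dual Selmer group of $N$. These two have the same dimension by the Greenberg--Wiles formula. So $\dim\Sel_\cG$ is even.

The structures $\cF$ and $\cG$ agree at non-split places. By \eqref{eq:dimF} and \eqref{eq:MR}, the parity of $W_2$ is therefore that of $\sum_w(t_w-n/2)$. The sum is over an even number of places $w\mid p$ of $K_2$, one for each added integer $b$. Here $t_w$ counts the weights of $\Pi_n$ on one side of $b$, so it is odd exactly when $b$ lies in an odd gap. The sum is even by Lemma~\ref{lem:Pad}.

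\emph{Step 3: the parities of $W_1$ and $W_3$.} Choose a place $v$ of $F$ whose Frobenius is $c$ in a Galois extension containing $K_1K_2(\mu_p)$ and the fields cut out by all our lattices modulo $p$. Then $v$ is inert in $E$ and splits completely in $K_1^+K_2^+$. There is a ramified character $\omega$ of $E_v^\times/F_v^\times$ of order $p$. We use twists of $p$-power order which are trivial at all non-split places other than the one named, and compute with Lemma~\ref{lem:Local} and \eqref{eq:MR}.
\begin{itemize}
\item Twist $\chi_1$ by $\omega$ at one place above $v$. This changes the parities of $W_1,W_2,W_3$ by $m$, $0$ and $d_2$.
\item Twist $\chi_1$ in the same way, and $\chi_2$ by $\omega^{-1}$ at one place above $v$. Then $\chi_1\chi_2^{-1}$ ramifies at $d_1+d_2-1$ places above $v$. So the parities change by $m$, $n$ and $d_1+d_2-1$.
\end{itemize}
Modulo $2$, these changes are $(1,0,0)$ and $(1,0,1)$. Using a new $v$ each time, we can make all three parities even.

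\emph{Step 4: vanishing.} The representation $W_0$ is of type (b) in Proposition~\ref{prop:Twist}, since the added weights differ from those of $\Pi_n$. Apply that proposition to $W_0,W_1$, taking $z$ in an inertia group above $r_1$, and twist $\chi_1$ accordingly. This twist is trivial at all non-split places, so the parity of $W_3$ is unchanged. Then apply it to $W_2,W_3$, with $z$ above $r_0$, and twist $\chi_2$. Now
\[
\h^1_f(K_1,W_0)=\h^1_f(K_1,W_1)=\h^1_f(K_2,W_2)=\h^1_f(K_1K_2,\chi_1\chi_2^{-1})=0.
\]

\begin{prop}\label{prop:Aux}
The pair $\Pi^\flat=\Pi_n\boxplus\Sigma_1$, $\Pi=\Pi_m\boxplus\Sigma_2$ satisfies Assumption~\ref{ass}. Any $g$ as in Theorem~\ref{thm:main}(iii) can be made admissible by multiplying it by elements of inertia groups above $\ell_1\ell_2r_1r_2$.
\end{prop}
\begin{proof}
We have
\[
L(s,\Pi^\flat\times\Pi^\vee)=L(s,\Pi_n\times\Pi_m^\vee)\,L(s,\Pi^\vee_{m,K_1}\otimes\chi_1)\,L(s,\Pi_{n,K_2}\otimes\chi_2^{-1})\,L(s,\chi_1\chi_2^{-1}).
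\]
The last three representations are cuspidal and ordinary. Their central values are non-zero by Theorem~\ref{thm:Conv}. This gives (a). Conditions (b) and (c) follow from (ii) and Steps 1 and 4. Here we use that $p>n$, so that irreducibility over $E(\mu_p)$ implies irreducibility over $E(\mu_{p^\infty})$.

The inertia groups in the statement act trivially on $V_n$, $V_m$ and $\mu_{p^\infty}$. For (d), take the element from (ii) and use inertia above $\ell_1$ to make it trivial on $K_1$. Inertia above $r_1$ then rescales its $d_1$ eigenvalues on $\bar V_{\Sigma_1}$ independently, each in more than $6r+6$ ways. So all eigenvalues can be made distinct.

Similarly, arrange that $g$ acts on each $L_i$ as the involution. Then $g^2\in\Gal_{K_i}$. Its eigenvalues come in pairs $(x,u^2/x)$ on $V_{\Sigma_1}$ and $(x,1/x)$ on $V_{\Sigma_2}$. Multiplying $g$ by inertia at a place above $r_i$ rescales one such $x$ and leaves the other pairs alone.

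For $\Sigma_1$, choose the pairs one at a time. Each $\bar x$ must avoid $y$ and $u^{\pm2}y$ for the eigenvalues $y$ already present, and $\bar x^2$ must avoid $1,u^2,u^4$. This excludes at most $6r+6$ values. For $\Sigma_2$ we need only avoid $x=1$.
\end{proof}

\subsection{Conclusion}\label{ss:End}
Since $V^c\simeq V^\vee(1)$, it suffices to show that $\h^1_f(E,V^\vee(1))=0$. Suppose $s$ is a non-zero class in it. Let $g$ be as in (iii), and let $\mathrm{pr}$ be the projection of $V^\vee(1)$ to its line of $g^2$-coinvariants. We show that $g$ can be chosen with $\mathrm{pr}\,s(g^2)\neq0$.

Let $L$ be the field cut out by $V_n$, $V_m$ and $\mu_{p^\infty}$. The group $\Gal(L/E)$ has reductive Lie algebra, which acts semisimply on $V^\vee(1)$ and has no invariants by purity. So $\h^1(L/E,V^\vee(1))=0$, and $s(\Gal_L)$ spans $V^\vee(1)$. For $h\in\Gal_L$, the element $gh$ also satisfies (iii), and
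\[
\mathrm{pr}\,s((gh)^2)=\mathrm{pr}\,s(g^2)+\mathrm{pr}\big(s(h)+s(g^{-1}hg)\big).
\]
It is enough to make the last term non-zero for some $h$.

If $V\not\simeq V^c$, then $h\mapsto s(h)$ and $h\mapsto s(g^{-1}hg)$ are equivariant maps to non-isomorphic irreducible representations. So they are jointly spanning, and we are done.

If $V\simeq V^c$, extend $V^\vee(1)$ to $\Gal_F$ and take $s$ to be an eigenvector for $\Gal(E/F)$. The last term is then $(1\pm\varepsilon)\,\mathrm{pr}\,s(h)$, where $\varepsilon$ is the sign by which $g$ acts on the line. Multiplying $g$ by the element in (iv) reverses $\varepsilon$ and preserves (iii). So we are done in this case too.

The class $s$ is unramified above $\ell_1\ell_2r_1r_2$. By Proposition~\ref{prop:Aux}, we can therefore make $g$ admissible without changing $s(g^2)$. This contradicts Theorem~\ref{thm:Rec}, and Theorem~\ref{thm:main} is proved. \qed

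\subsection{Applications}\label{ss:App}
\begin{proof}[Proof of Corollary~\ref{cor:main}]
The representations $\Pi_n,\Pi_m$ exist and are cuspidal by \cite{NT} and solvable base change. Their weights are symmetric, so \eqref{eq:par} holds. Let $k_1,k_2$ be the weights of $f_1,f_2$; both are even. By \cite{Loe}, for all large $p$ the joint image of $\Gal_E$ under the two representations and $\epsilon$ is
\[
\{(x_1,x_2,u)\in\GL_2(\Z_p)^2\times\Z_p^\times:\det x_i=u^{k_i-1}\}.
\]
The coset $\Gal_F\smallsetminus\Gal_E$ has the same image. This gives (ii), and the element $(-1,1,1)$ gives (iv).

For (iii), let $\gamma\in\Z_p^\times$ be a primitive root modulo $p$, and put $u=\gamma^{n-1}$. Since $u^{k_1-1}\gamma$ is a square, there is a diagonal $x_1$ with determinant $u^{k_1-1}$ whose entries have ratio $\gamma$. The eigenvalues of $g^2$ on $V_n$ are then $1,\gamma^2,\dots,\gamma^{2n-2}=u^2$. For $p>4n$ they are distinct modulo $p$, and only the extreme pair has ratio $u^2$. For a generic diagonal $x_2$, the only eigenvalue shared by $V_n$ and $V_m$ is $1$, and it is simple on both. This proves part (1).

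For part (2), take $2r=n$, omit $\Sigma_1$, and add to $\Pi_m$ the integers $b$ with $(m-1)/2<|b|\leq r$. By symmetry, an even number of them lie in odd gaps. The ordinary primes of a non-CM elliptic curve over $\Q$ have density one. So there is a large prime $p'$ satisfying (i) and (ii). Carry out \S\ref{ss:Aux} at $p'$, for $\chi_2$ and $W_2$ only. This gives one representation $\Sigma_2$ with $L(\frac12,\Pi_n\times\Sigma_2^\vee)\neq0$.

Keep $\Sigma_2$ fixed. For every large prime $p$, Assumption~\ref{ass} holds, because its Selmer condition is now empty. The adjustment of $g$ in Proposition~\ref{prop:Aux} and the argument of \S\ref{ss:End} do not use (i). Hence \eqref{eq:BK} holds for all such $p$.
\end{proof}

\end{document}
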